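# The Tame–Wild Dichotomy over Arbitrary Fields and Infinite Dimensional Representations

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove that a finite dimensional algebra over an arbitrary field is either tame or wild. The proof uses no matrix reductions. It rests on a study of the homomorphisms between generic modules. As an application we compute the pure global dimension of every finite dimensional algebra. Over a field of cardinality $\aleph_t$ it is at most $2$ in the tame case and equal to $t+1$ in the wild case.

## Introduction.

Let $A$ be a finite dimensional algebra over a field $k$. For concealed canonical algebras, Reiten and Ringel [RR] showed how the generic module and the Prüfer modules of a separating tubular family control the category of all modules; see [AK] and [AHK] for later developments. Their theory works over any field, and it looks the same for tame and for wild algebras. This suggests two questions about an arbitrary algebra $A$. Is there, over every field, a division into tame and wild algebras, with the one-parameter families governed by generic modules? And can the difference be seen in the way arbitrary modules are built from finite dimensional ones? We answer both questions.

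Over algebraically closed fields the dichotomy is Drozd's theorem [D], and its relation to generic modules is due to Crawley-Boevey [CB1, CB2]. The theory was extended to perfect fields in [BPS]. Hereditary algebras over arbitrary fields were treated by Dlab and Ringel [DR], and a dichotomy for all artin algebras was conjectured in [CB3]. For an imperfect field one cannot pass to the algebraic closure. Indeed, a purely inseparable field extension is a simple algebra, but it may become the wild algebra $\bar k[x,y]/(x^3,y^3)$.

To state the results we need some notation. We write $\operatorname{Mod}A$ for the category of all left $A$-modules, $\otimes$ for $\otimes_k$, and $A_K=A\otimes K$. Separable field extensions are allowed to be transcendental. A linear functor between module categories is *coherent* if it commutes with direct limits and products. We denote by $\Lambda_n(K)$ the Kronecker algebra over $K$ with $n$ arrows, and write its modules as $(Q_1,Q_0;q_1,\dots,q_n)$.

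We call $A$ *wild* if for every $n$ there are a finite separable extension $k'/k$ and $k'$-linear coherent functors
$$T:\operatorname{Mod}\Lambda_n(k')\to\operatorname{Mod}A_{k'},\qquad \Phi:\operatorname{Mod}A_{k'}\to\operatorname{Mod}\Lambda_n(k')$$
such that the identity functor is a direct summand of $\Phi T$. This is wildness in the sense of interpretation functors, compare [GP].

Let $X$ be a finite dimensional $A_K$-module. As an $A$-module, $X$ is a direct sum of indecomposable modules $G$, each of which is finite dimensional or generic. The division ring $D_G=\operatorname{End}(G)/\operatorname{rad}$ is finite dimensional over its centre $Z_G$, and $Z_G$ is a finitely generated field extension of $k$ (section 1). The space $V_G(X)=\operatorname{Hom}_A(G,X)/\operatorname{rad}$ is a finite dimensional module over $D_G\otimes K$. We call $A$ *tame* if the following holds for every separable extension $K/k$.

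(T1) Every finite dimensional indecomposable $A_K$-module $X$ is a direct sum of copies of a single $G$, called its *type*, and $\operatorname{trdeg}_kZ_G\le1$.

(T2) The module $V_G(X)$ is indecomposable, and it determines $X$ among the indecomposable modules of type $G$.

If $\operatorname{trdeg}Z_G=1$, a finite dimensional indecomposable $D_G\otimes K$-module is uniserial. It is given by its length and by a closed point of the curve $\operatorname{Spec}(Z_G\otimes K)$. So every generic module which occurs gives a one-parameter family of uniserial categories, just as the generic module of [RR] belongs to a tubular family.

**Theorem 1.** *A finite dimensional algebra over an arbitrary field is either tame or wild, and not both. In the tame case, every finite dimensional indecomposable $D_G\otimes K$-module occurs as $V_G(X)$.*

Only finitely many curves are needed in each dimension.

**Theorem 2.** *Let $A$ be tame and $d\ge1$. There are finitely many locally closed subvarieties $\mathcal U_i$ of the scheme of $d$-dimensional $A$-modules, and algebraic families $(V_p)_{p\in\mathcal U_i}$ of $\mathcal O_i$-modules, with the following properties.*

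(a) *Each $\mathcal O_i$ is a finite dimensional division algebra, or an Azumaya algebra over a regular affine curve.*

(b) *For $K/k$ separable, every indecomposable $A_K$-module of dimension $d$ is the module $X_p$ given by a $K$-point $p$ of some $\mathcal U_i$.*

(c) *If $p,q$ are $K$-points of $\mathcal U_i$ with $X_p,X_q$ indecomposable, then $V_p$ is indecomposable, and $X_p\simeq X_q$ if and only if $V_p\simeq V_q$.*

For algebraically closed $k$ these notions of tame and wild agree with the usual ones (section 5), so we also obtain a new proof of the dichotomy in that case.

We turn to the second question. The *pure projective dimension* $\operatorname{ppd}N$ of a module $N$ is the minimal length of a pure exact resolution of $N$ by direct sums of finite dimensional modules. Its supremum is the *pure global dimension* of $A$. This is zero precisely for algebras of finite type [A2, RT], and it is at most $t+1$ if $|k|\le\aleph_t$ [GJ]. Baer, Brune and Lenzing [BL, BBL] proposed to read off the representation type from this invariant. Over uncountable algebraically closed fields they found the value $2$ for tame hereditary algebras (see also [Ok]), and the value $t+1$ for several classes of wild algebras; see [JL] for an account. We know of no earlier general result, even for $k$ algebraically closed.

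**Theorem 3.** *Let $t$ be minimal with $|k|\le\aleph_t$. The pure global dimension of $A$ is*

- *$0$, if $A$ has finitely many finite dimensional indecomposable modules;*
- *$1$, if their number is countably infinite;*
- *$2$, if their number is uncountable and $A$ is tame;*
- *$t+1$, if $A$ is wild (read $\infty$ if $t$ is infinite).*

So for $|k|\ge\aleph_2$, an algebra is tame if and only if every module has a pure resolution of length two by direct sums of finite dimensional modules.

We should say what is not claimed. The conjecture of [CB3] is phrased in terms of all generic modules, whereas we only deal with those which are finite dimensional over some commutative field. Also, our functor $T$ need not preserve indecomposability.

The description of endofinite modules by quotients of the category of coherent functors is taken from [CB3], [K] and [P]. The configuration in section 4 is the familiar source of wildness for invariant subspaces of nilpotent operators, see [RS]. The reduction of lower bounds to Osofsky's theorem is the method of [BL]. Self-extensions arising from derivations of a coefficient field were recently used in [CCWX] to characterize tameness by the Auslander–Reiten translation.

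The paper is organized as follows. Section 1 attaches a locally finite category to a module over an extension field, and section 2 studies actions of a field on its objects. Sections 3 and 4 exhibit two sources of wildness. Section 5 shows that there are no others and proves Theorems 1 and 2. The upper bounds of Theorem 3 are established in section 6 and the lower bounds in section 7.

## 1. A locally finite category.

We recall the following from [K] and [P]. The coherent functors $\operatorname{Mod}A\to\operatorname{Mod}k$ form an abelian category $\mathcal A$. Every object of $\mathcal A$ is a subquotient of a finite power of the forgetful functor $F_0$. Evaluation identifies $\operatorname{Mod}A$ with the category of exact $k$-linear functors $\mathcal A\to\operatorname{Mod}k$.

Fix a finite dimensional $A_{K_0}$-module $X_0$, where $K_0$ is any extension of $k$. Let $\mathcal L$ be the quotient of $\mathcal A$ by the Serre subcategory of functors vanishing on $X_0$. Evaluation at $X_0$ is exact and faithful on $\mathcal L$, and its values are finite dimensional $K_0$-spaces. Hence $\mathcal L$ is a length category. It has finitely many simple objects, and all Loewy lengths are bounded by that of $F_0$.

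Let $\mathcal G$ be the category of left exact $k$-linear functors $\mathcal L\to\operatorname{Mod}k$. By [G, Chapter II], this is a locally finite Grothendieck category. Its objects of finite length form $\mathcal L^{\rm op}$, and its injective objects are the exact functors. Thus *the injective objects of $\mathcal G$ form a full subcategory of $\operatorname{Mod}A$*. This subcategory contains $X_0$, and the underlying space of such a module $N$ is $\operatorname{Hom}(F_0,N)$. Every object of $\mathcal G$ has a finite socle series.

For a simple object $S$ of $\mathcal G$, let $D_S=\operatorname{End}S$, let $Z_S$ be its centre, and put $V_S(N)=\operatorname{Hom}(S,N)$. The injective envelope $G$ of $S$ is an indecomposable $A$-module of finite length over its endomorphism ring. It is finite dimensional if $D_S$ is, and generic otherwise. We have $D_G=D_S$ and $V_G=V_S$, so these data depend only on $G$ and not on $X_0$. Every injective object is a direct sum of such modules $G$. When we compare several modules over one field, we take their direct sum as $X_0$.

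**Lemma 1.** *The division ring $D_S$ is finite dimensional over $Z_S$, and $Z_S$ is finitely generated over $k$.*

Proof: The module $X_0$ is defined over a finitely generated subfield of $K_0$, and replacing $K_0$ by this subfield does not change $\mathcal L$. The ring $D_S$ acts faithfully on the finite dimensional $K_0$-space $V_S(X_0)$. So it satisfies a polynomial identity, and Kaplansky's theorem gives the first assertion. The field $Z_S$ embeds into a residue field of the finite dimensional commutative algebra $Z_SK_0\subseteq\operatorname{End}_{K_0}V_S(X_0)$. This residue field is finitely generated over $k$, hence so is $Z_S$. $\square$

The following observation will be used to produce coherent functors.

$(*)$ Let $N$ vary over the $A_K$-modules which are injective objects of $\mathcal G$. Suppose that a $\Lambda_n(K)$-module is built by finite sums, kernels and cokernels from spaces $\operatorname{Hom}(F,N)$ with $F$ of finite length, using $K$-linear combinations of maps induced by morphisms of $\mathcal G$. Then this construction is the restriction of a coherent functor $\operatorname{Mod}A_K\to\operatorname{Mod}\Lambda_n(K)$.

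Indeed, the construction takes place in a Serre quotient of the category of coherent functors on $\operatorname{Mod}A_K$. Finitely many parallel morphisms in a Serre quotient can be lifted, after replacing the source by a subobject and the target by a quotient.

## 2. Actions of a field.

In this section we assume that $\operatorname{trdeg}Z_S\le1$ for all simple objects $S$ of $\mathcal G$. Let $K/k$ be separable. Then $Z_S\otimes K$ is a regular noetherian ring of dimension at most $\operatorname{trdeg}Z_S$, and $D_S\otimes K$ is an Azumaya algebra over it. Therefore *$D_S\otimes K$ is hereditary, and it is semisimple if $\operatorname{trdeg}Z_S=0$.*

A *$K$-object* is an object $M$ of $\mathcal G$ with a $k$-algebra map $K\to\operatorname{End}M$. A $K$-object which is injective in $\mathcal G$ will be called a *$K$-point*. It is an $A_K$-module, and it is finite dimensional if and only if all its spaces $V_S$ are.

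Let $M$ be a $K$-object and $Y$ a $K$-point. Then $\operatorname{Hom}(M,Y)$ is a $K$-bimodule, and we write $H^i(M,Y)$ for its Hochschild cohomology over $k$. Thus $H^0(M,Y)$ consists of the $K$-linear maps. A derivation $\delta:K\to\operatorname{Hom}(M,Y)$ defines an extension of $K$-objects: the underlying object is $Y\oplus M$, and $c\in K$ acts as $\left(\begin{smallmatrix}c&\delta(c)\\0&c\end{smallmatrix}\right)$. Since $Y$ is injective, short exact sequences of $K$-objects give long exact sequences for $H^*(-,Y)$.

**Lemma 2.** *If $M$ is semisimple, then*
$$H^i(M,Y)=\prod\nolimits_S\operatorname{Ext}^i_{D_S\otimes K}(V_S(M),V_S(Y)).$$
*For every $K$-object $M$ we have $H^2(M,Y)=0$.*

Proof: For semisimple $M$ we have $\operatorname{Hom}(M,Y)=\prod_S\operatorname{Hom}_{D_S}(V_S(M),V_S(Y))$. The formula is now the standard change of rings isomorphism, which applies since $D_S$ is a division ring. The right hand side vanishes for $i=2$. For general $M$ use the socle series. $\square$

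**Lemma 3.** *Let a $D_S\otimes K$-module $V_S$ be given for every $S$. Then there is a $K$-point $Y$ with $V_S(Y)\simeq V_S$ for all $S$.*

Proof: Let $Y$ be the injective envelope of $\bigoplus_SV_S\otimes_{D_S}S$, and let $E=\operatorname{End}Y$. Let $I_i\subseteq E$ be the ideal of maps vanishing on $\operatorname{soc}^iY$. Then $E/I_1=\operatorname{End}(\operatorname{soc}Y)$, so we are given a map $K\to E/I_1$.

The elements of $I_1$ map $\operatorname{soc}^{i+1}Y$ into $\operatorname{soc}^iY$. Hence $K$ acts on $M_i=\operatorname{soc}^{i+1}Y/\operatorname{soc}^iY$, and $I_1I_i+I_iI_1\subseteq I_{i+1}$. So $I_i/I_{i+1}=\operatorname{Hom}(M_i,\operatorname{soc}Y)$ is an ideal of square zero in $E/I_{i+1}$. The obstruction to lifting a map $K\to E/I_i$ to $E/I_{i+1}$ lies in the second Hochschild cohomology of this bimodule. That group is $\prod_S\operatorname{Ext}^2_{D_S\otimes K}(V_S(M_i),V_S)=0$. Since $I_i=0$ for large $i$, the action of $K$ lifts to $Y$. $\square$

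## 3. Two independent parameters.

We first show that wildness may be tested over transcendental extensions.

**Lemma 4.** *Fix $n$. If functors $T,\Phi$ as in the definition of wildness exist over some separable extension $K$ of $k$, then they exist over a finite separable extension. If they exist over one field, they exist over every extension of it. In particular, for $K/k$ separable, $A$ is wild if and only if $A_K$ is wild.*

Proof: Coherent functors, and natural transformations between them, are given by finitely many pp formulas. Take formulas for $T$, $\Phi$ and for maps $\operatorname{id}\to\Phi T\to\operatorname{id}$ whose composition is the identity. That they define such data is expressed by finitely many implications between pp formulas. Each implication is witnessed by a solution of a system of matrix equations [P, Chapter 1].

So everything is defined over a finitely generated subalgebra $R\subseteq K$, and remains valid along any homomorphism from $R$ to a field. The quotient field of $R$ is separable over $k$. Hence $R$ has a residue field which is finite and separable over $k$. $\square$

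**Proposition 1.** *If $\operatorname{trdeg}Z_S\ge2$ for some simple object $S$ of $\mathcal G$, then $A$ is wild.*

Proof: Let $u_1,u_2\in Z_S$ be algebraically independent. We may assume that $K_0$ is finitely generated. After a finite extension of $K_0$, the commuting operators $u_1,u_2$ on $V_S(X_0)$ have a joint eigenvalue $(a_1,a_2)$. The elements $a_1,a_2$ are algebraically independent, since $k(u_1,u_2)$ acts. Let $V$ be the joint generalized eigenspace, and let $N_i$ be the restriction of $u_i-a_i$ to $V$. In characteristic $p$ we replace $u_i$ and $a_i$ by their $p^e$-th powers, for large $e$, and so achieve $N_1=N_2=0$.

Let $K\subseteq K_0$ be generated by a transcendence basis containing $a_1,a_2$. We regard $X_0$ as a finite dimensional $A_K$-module. Choose a non-zero monomial $\mu=N_1^\alpha N_2^\beta$ of maximal degree $j=\alpha+\beta$. In characteristic $p$ we have $j=0$ and $\mu=1$.

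Let $n\ge2$ and $m=(n-1)(j+1)$. For a $\Lambda_n(K)$-module $Q=(Q_1,Q_0;q_0,\dots,q_{n-1})$ we define a graded $K[s_1,s_2]$-module $M(Q)$ as follows.

- In degrees less than $m$ it agrees with $K[s_1,s_2]\otimes_KQ_1$.
- In degree $m$ it is $Q_0$, and in higher degrees it is zero.
- The monomial $s_1^is_2^{m-i}$ acts from degree $0$ to degree $m$ as $q_h$ if $i=h(j+1)$, and as zero if $j+1$ does not divide $i$.

We give $M(Q)$ a second $K$-structure, letting $a_i$ act as $a_i+s_i$ and the other elements of the transcendence basis as before. Put $T(Q)=X_0\otimes_KM(Q)$. Here the tensor product is formed with the second structure, and $K$ acts on the result through the first one. As an $A$-module, $T(Q)$ is a direct sum of copies of $X_0$.

We have $V_S(T(Q))=V_S(X_0)\otimes_KM(Q)$. The joint kernel of sufficiently high powers of $u_1-a_1$ and $u_2-a_2$ on this space is $V\otimes_KM(Q)$, and there $u_i-a_i$ acts as $N_i\otimes1+1\otimes s_i$. For $i=h(j+1)$ consider
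$$\vartheta_h=(u_1-a_1)^{\alpha+i}(u_2-a_2)^{\beta+m-i}.$$
Its binomial expansion consists of multiples of $N_1^{\alpha'}N_2^{\beta'}\otimes s_1^{\alpha+i-\alpha'}s_2^{\beta+m-i-\beta'}$. Such a term vanishes unless $\alpha'+\beta'=j$ and $j+1$ divides $\alpha-\alpha'$. These conditions force $\alpha'=\alpha$. Hence $\vartheta_h$ is $c_h=\binom{\alpha+i}{\alpha}\binom{\beta+m-i}{\beta}$ times the composition
$$V\otimes_KM(Q)\longrightarrow V\otimes_KQ_1\xrightarrow{\ \mu\otimes q_h\ }V\otimes_KQ_0\longrightarrow V\otimes_KM(Q).$$
The scalar $c_h$ is non-zero, since the characteristic is zero or $\alpha=\beta=0$.

By $(*)$, there is a coherent functor $\Phi$ such that $\Phi T(Q)$ is the Kronecker module given by the operators $c_h^{-1}\vartheta_h$ on $V\otimes_KM(Q)$. Choose $w\in V$ with $\mu w\ne0$, and a basis of $V$ containing $\mu w$. Then $(w\otimes Q_1,\mu w\otimes Q_0)$ is a direct summand of $\Phi T(Q)$ isomorphic to $Q$, naturally in $Q$. Now apply Lemma 4. $\square$

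## 4. Extensions supported on a curve.

Assume again that $\operatorname{trdeg}Z_S\le1$ for all $S$. Let $S,S'$ be simple objects, possibly equal, whose centres $Z,Z'$ both have transcendence degree one. Write $D,D'$ for their endomorphism rings. Then $B=\operatorname{Ext}^1_{\mathcal G}(S,S')$ is a $D'$-$D$-bimodule.

**Proposition 2.** *If $B$ has a non-zero subbimodule $B_0$ which is finite dimensional over $D$ and over $D'$, then $A$ is wild.*

Proof: We may assume that $B_0$ is simple. Then $Z'\otimes Z$ acts on $B_0$ through a field $L$ which is finite over both centres. Let $\lambda:Z'\to L$ and $\rho:Z\to L$ be the two embeddings. We are going to encode systems of $n$ subspaces of a vector space.

**The functors.** Let $C=\operatorname{Hom}_{D'}(B_0,S')$. This is a finite sum of copies of $S'$, and $D$ acts on it. Let
$$0\to C\to H\to S\to0$$
be the extension corresponding to the inclusion in $\operatorname{Hom}_{D'}(B_0,B)=\operatorname{Ext}^1(S,C)$. For an injective object $N$ we obtain an exact sequence
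$$0\to V(N)\to H(N)\to C(N)\to0,$$
where $V=V_S$, $H(N)=\operatorname{Hom}(H,N)$ and $C(N)=V_{S'}(N)\otimes_{D'}B_0$. The class of $H$ commutes with the action of $D$. So every $z\in Z$ lifts to an endomorphism $\tilde z$ of $H$ which induces $z$ on $C$ and on $S$.

Let $K$ be the separable closure of a rational function field in one variable over $k$. The maximal ideals of finite codimension in $Z\otimes K$ correspond bijectively to the $k$-embeddings $Z\to\bar K$, and likewise for $Z'$. Fix an embedding $\sigma:L\to\bar K$. Let $\mathfrak m\subset Z\otimes K$ and $\mathfrak m'\subset Z'\otimes K$ correspond to $\sigma\rho$ and $\sigma\lambda$.

Choose a local parameter $\varepsilon=\sum z_j\otimes c_j\in Z\otimes K$ at $\mathfrak m$. If $S=S'$ and $\lambda\ne\rho$, consider the finitely many points $\tau\rho$, where $\tau:L\to\bar K$ satisfies $\tau\lambda=\sigma\rho$. They are all different from $\mathfrak m$, and we require $\varepsilon$ to be a unit at each of them.

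For a $K$-point $N$, the operator $\tilde\varepsilon=\sum\tilde z_jc_j$ acts on $H(N)$, naturally in $N$. It induces $\varepsilon$ on $V(N)$ and on $C(N)$. So there are natural connecting maps
$$\theta_a:\ \operatorname{Ker}(\varepsilon^a\,|\,C(N))\longrightarrow V(N)/\varepsilon^aV(N),$$
induced by $\tilde\varepsilon^a$. Their images are the subspaces $(\tilde\varepsilon^aH(N)\cap V(N))/\varepsilon^aV(N)$.

Let $P$ be the indecomposable projective module over the completion of $D\otimes K$ at $\mathfrak m$, and put $J_a=P/\varepsilon^aP$. Since $D\otimes K$ is an Azumaya algebra, every finite dimensional module supported at $\mathfrak m$ is a direct sum of modules $J_a$. The Prüfer module $J_\infty=\varinjlim J_a$ is injective.

**The modules $X_i$.** By Lemma 3 there is a $K$-point $X$ with $V_{S'}(X)=(D'\otimes K)/\mathfrak m'^{\,e}$ and all other spaces $V_{S''}(X)$ zero. Then $C(X)=(K\otimes B_0)/\mathfrak m'^{\,e}(K\otimes B_0)$, and $K\otimes B_0$ is free over $L\otimes K$. Localizing at $\sigma$, we see that the nilpotency index of $\varepsilon$ on the $\mathfrak m$-primary part of $C(X)$ tends to infinity with $e$. So we can choose finite dimensional $K$-points $X_1,\dots,X_n$ such that $C(X_i)$ has a direct summand $J_{a_i}$, where
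$$a_1\ge n+2,\qquad a_{i+1}\ge a_i+2.$$
Choose $r$ with $\varepsilon^rV(X_i)=\varepsilon^{r+1}V(X_i)$ for all $i$, and choose $b>\max(a_n,\,r+n+1)$.

**The module $Y$.** Let $Y_\infty$ be a $K$-point with $V(Y_\infty)=J_\infty$ and all other spaces $V_{S''}(Y_\infty)$ zero. Since $J_\infty$ is injective, Lemma 2 gives $H^1(M,Y_\infty)=0$ for every $K$-object $M$. Hence $\varepsilon$ extends from the socle to a $K$-linear endomorphism $\hat\varepsilon$ of $Y_\infty$.

By induction on the length, $\hat\varepsilon$ is surjective on $\operatorname{Hom}(F,Y_\infty)$ for all $F$ of finite length. Therefore $Y=\operatorname{Ker}\hat\varepsilon^{\,b}$ is again an exact functor on $\mathcal L$. So $Y$ is a finite dimensional $K$-point with $V(Y)=J_b$. We claim:

(1) *For $N=Y$, the image of $\theta_a$ is contained in $\varepsilon^{a-1}J_b/\varepsilon^aJ_b$.*

If $S\ne S'$, then $C(Y)=0$. If $S=S'$ and $\lambda\ne\rho$, then $\varepsilon$ is invertible on $C(Y)$, by its choice. In both cases $\theta_a=0$.

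In the remaining case, $\hat\varepsilon$ and $\tilde\varepsilon$ commute on $H(Y)$, and they agree on $V(Y)$ and on $C(Y)$. So $\nu=\tilde\varepsilon-\hat\varepsilon$ maps $H(Y)$ into $V(Y)$ and has square zero. It follows that $\tilde\varepsilon^a=\hat\varepsilon^a+a\hat\varepsilon^{a-1}\nu$. Moreover $V(Y)$ is free over the self-injective ring $K[\hat\varepsilon]/(\hat\varepsilon^b)$, so it is a direct summand of $H(Y)$ over this ring. Thus, if $\varepsilon^a$ kills the image of $h\in H(Y)$ in $C(Y)$, then $\hat\varepsilon^ah\in\varepsilon^aV(Y)$. This proves (1).

**The extensions $E_i$.** Let $\eta_i\in\operatorname{Ext}^1_{D\otimes K}(C(X_i),J_b)$ be the following class. On the summand $J_{a_i}$ it is the pushout of
$$0\to P\xrightarrow{\ \varepsilon^{a_i}\ }P\to J_{a_i}\to0$$
along $\varepsilon^i:P\to J_b$. On a complement of $J_{a_i}$ it is zero. Directly from this description:

(2) *The connecting map of $\eta_j$ for $\varepsilon^a$ has image $\varepsilon^{\,j+\max(a-a_j,0)}J_b$, modulo $\varepsilon^aJ_b$.*

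The inclusion $B_0\subseteq B$ gives an embedding
$$C(X_i)\subseteq\operatorname{Ext}^1(S,\operatorname{soc}X_i)=\operatorname{Hom}(S,X_i/\operatorname{soc}X_i).$$
So $C(X_i)\otimes_DS$ is a $K$-subobject of $X_i/\operatorname{soc}X_i$. If $f:X_i\to Y$ vanishes on the socle, its restriction to this subobject is the map $f_H:C(X_i)\to V(Y)$ induced by $H(f)$. By Lemma 2, the restriction map
$$H^1(X_i/\operatorname{soc}X_i,\,Y)\to\operatorname{Ext}^1_{D\otimes K}(C(X_i),J_b)$$
is surjective. Choose a derivation $\delta_i:K\to\operatorname{Hom}(X_i/\operatorname{soc}X_i,Y)$ which is mapped to $\eta_i$. It defines an extension
$$0\to Y\to E_i\to X_i\to0$$
of $A_K$-modules which splits over $A$.

Since the values of $\delta_i$ vanish on the socle, the decompositions $V(E_i)=J_b\oplus V(X_i)$ and $C(E_i)=C(Y)\oplus C(X_i)$ are $K$-linear. On $H(E_i)=H(Y)\oplus H(X_i)$, the off-diagonal entry of $\tilde\varepsilon$ is the map $\sum_jz_j\,\delta_i(c_j)_H:C(X_i)\to J_b$. This is also the off-diagonal entry of $\varepsilon$ in the extension $\eta_i$. Consequently:

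(3) *For $N=E_i$, the component of $\theta_a$ from $C(X_i)$ to $J_b$ is the connecting map of $\eta_i$.*

**Encoding subspaces.** Let $U_1,\dots,U_n$ be subspaces of a $K$-space $U$. Let $N$ be the pushout of
$$Y\otimes_KU\longleftarrow\bigoplus\nolimits_iY\otimes_KU_i\longrightarrow\bigoplus\nolimits_iE_i\otimes_KU_i .$$
The right hand map splits over $A$. So $N$ is a $K$-point, and the functors $V,H,C$ preserve this pushout. In particular
$$V(N)=(J_b\otimes_KU)\oplus V_1,\qquad V_1=\bigoplus\nolimits_iV(X_i)\otimes_KU_i,\qquad\varepsilon^rV_1=\varepsilon^{r+1}V_1 .$$

Put $N_i=\tilde\varepsilon^{a_i}H(N)\cap V(N)$. We compute the projection of $N_i$ to $J_b\otimes_KU$ modulo $\varepsilon^{i+1}$. By (1), the summand $C(Y)\otimes_KU$ of $C(N)$ contributes nothing. By (2) and (3), the summand $C(X_j)\otimes_KU_j$ contributes $\varepsilon^{\,j+\max(a_i-a_j,0)}J_b\otimes_KU_j$. This exponent is larger than $i$ for $j\ne i$, and it equals $i$ for $j=i$. So the projection is $\varepsilon^iJ_b\otimes_KU_i$, modulo $\varepsilon^{i+1}$.

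Now let $\Phi_0(N)=\varepsilon^rV(N)/\varepsilon^{r+1}V(N)$. Let $\Phi_i(N)\subseteq\Phi_0(N)$ consist of the classes of those $y\in\varepsilon^rV(N)$ with
$$\varepsilon^iy\in\varepsilon^rN_i+\varepsilon^{r+i+1}V(N).$$
The summand $V_1$ does not affect these spaces, and $b>r+n+1$. We conclude that, naturally in the system of subspaces,
$$\Phi_0(N)\simeq J_1\otimes_KU,\qquad\Phi_i(N)\simeq J_1\otimes_KU_i .$$

Finally, a Kronecker module $(Q_1,Q_0;q_1,\dots,q_{n-2})$ gives $n$ subspaces of $U=Q_1\oplus Q_0$, namely $Q_1$, $Q_0$ and the graphs of the maps $q_h$. Let $T(Q)$ be the corresponding module $N$. The Kronecker module is recovered from these subspaces by sums and intersections. So $(*)$ yields a coherent functor $\Phi$ with $\Phi T(Q)\simeq J_1\otimes_KQ$. Since $n$ is arbitrary, Lemma 4 shows that $A$ is wild. $\square$

## 5. The dichotomy.

We now show that Propositions 1 and 2 describe the only obstructions to tameness.

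**Lemma 5.** *Assume that $A$ is not wild. Let $K/k$ be separable, and let $X,Y$ be finite dimensional $A_K$-modules. Then $H^1(X/\operatorname{soc}X,Y)=0$, the socle being formed in $\mathcal G$.*

Proof: By Proposition 1, the results of section 2 apply. By Lemma 2, it is enough to show that $\operatorname{Ext}^1_{D_S\otimes K}(V_S(M_i),V_S(Y))=0$ for all $S$ and all layers $M_i=\operatorname{soc}^{i+1}X/\operatorname{soc}^iX$ with $i\ge1$. This is clear if $\operatorname{trdeg}Z_S=0$. Otherwise write $D=D_S$ and choose a transcendental element $x\in Z_S$.

The connecting map embeds $V_S(M_i)$ into
$$\operatorname{Ext}^1(S,M_{i-1})=\bigoplus\nolimits_{S'}V_{S'}(M_{i-1})\otimes_{D_{S'}}\operatorname{Ext}^1(S,S').$$
Consider one summand $W\otimes_{D'}B$, where $W$ is a $D'\otimes K$-module. We claim that it is torsionfree over $k(x)\otimes K$.

If $\operatorname{trdeg}Z_{S'}=0$, then $W$ is projective. So $W\otimes_{D'}B$ is a summand of a sum of copies of $K\otimes B$, and $K\otimes B$ is free over $D\otimes K$.

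Otherwise choose a transcendental element $x'\in Z_{S'}$. The ring $R=k(x')\otimes k(x)$ is a principal ideal domain, and its proper factor rings are finite dimensional over $k(x)$ and over $k(x')$. A non-zero $R$-torsion element of $B$ would generate a subbimodule as in Proposition 2. Hence $B$ is torsionfree over $R$, and so it is a direct limit of free $R$-modules. Then $W\otimes_{k(x')}B$ is a direct limit of sums of copies of $W\otimes k(x)$. Therefore it is torsionfree over $k(x)\otimes K$.

Since $D'$ is a Frobenius algebra over $k(x')$, there is a bimodule embedding $D'\to D'\otimes_{k(x')}D'$. It induces an embedding of $W\otimes_{D'}B$ into $W\otimes_{k(x')}B$. This proves the claim.

So $V_S(M_i)$ is torsionfree over $k(x)\otimes K$. Its finitely generated submodules embed into free modules over the hereditary ring $D\otimes K$, and hence are projective. Thus $V_S(M_i)$ is flat. For a finite dimensional module $V$, the group $\operatorname{Ext}^1(V_S(M_i),V)$ is the $K$-dual of $\operatorname{Tor}_1(V_S(M_i),\operatorname{Hom}_K(V,K))$, so it vanishes. $\square$

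Proof of Theorem 1: Assume that $A$ is not wild. By Lemma 5, the restriction map
$$\operatorname{Hom}_{A_K}(X,Y)\longrightarrow\prod\nolimits_S\operatorname{Hom}_{D_S\otimes K}(V_S(X),V_S(Y))$$
is surjective. For $X=Y$ its kernel is nilpotent. So if $X$ is indecomposable, exactly one $V_S(X)$ is non-zero, and this module is indecomposable. Moreover, a map between injective objects which is invertible on the socles is invertible. Together with Proposition 1, this gives (T1) and (T2). The last assertion of the theorem follows from Lemma 3.

Now assume that $A$ is wild, and take $T,\Phi$ for $n=3$. Let $K=k'(z_1,z_2)$, let $Q=(K,K;1,z_1,z_2)$, and put $X=T(Q)$. Then $X$ is a finite dimensional $A_K$-module. The functor $\Psi(N)=\Phi(N\otimes k')$ from $\operatorname{Mod}A$ to $\operatorname{Mod}\Lambda_3(k)$ is coherent. Since $k'/k$ is separable, $X$ is a summand of $X\otimes k'$, and so $Q$ is a summand of $\Psi(X)$.

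Over $\Lambda_3(k)$, the module $Q$ is a direct sum of copies of a module with endomorphism ring $k(z_1,z_2)$. So the category $\mathcal L$ attached to $\Psi(X)$ has a simple object with this endomorphism ring. Composition with $\Psi$ sends it to a non-zero object of the category $\mathcal L$ attached to $X$. Looking at the socle of this object, we see that $k(z_1,z_2)$ embeds into a matrix ring over some $D_S$. Hence $\operatorname{trdeg}Z_S\ge2$, and (T1) fails. $\square$

Proof of Theorem 2: Call a field-valued point $p$ of the module scheme *admissible* if its field is separable over $k$ and $X_p$ is indecomposable. We use the following principle. Suppose that a set of points with values in separable extensions is dense in an irreducible variety. Then a suitable ultraproduct of these points lies over the generic point. Its field is again separable over $k$, and it inherits indecomposability and isomorphy of modules of bounded dimension, as well as their negations.

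By noetherian induction, it is enough to consider an irreducible subvariety $\mathcal U$ in which the admissible points are dense, and to establish (a) and (c) on a non-empty open subset of $\mathcal U$. Let $\xi$ be the generic point of $\mathcal U$. There is an admissible point over $\xi$, so $X_\xi$ is a direct sum of copies of a single module $G$.

If $G$ is finite dimensional, let $\mathcal O=D_G$. Otherwise let $\mathcal O\subset D_G$ be an Azumaya order over a regular affine model of $Z_G$. After shrinking $\mathcal U$, the $\mathcal O$-module $V_G(X_\xi)$ extends to a family $(V_p)$ on $\mathcal U$.

Consider the pairs of admissible points with values in a common field for which (c) fails. Suppose that an irreducible component of their closure in $\mathcal U\times\mathcal U$ dominates both factors. Then an ultraproduct is such a pair with both points lying over $\xi$. This contradicts (T2), because $D_G$ is a central localization of $\mathcal O$. So each component projects into a proper closed subset of one of the two factors. We remove these finitely many closed subsets from $\mathcal U$. $\square$

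**Remark.** Let $k$ be algebraically closed. If $A$ is tame in Drozd's sense, then $D_G\simeq k(x)$ for every generic module $G$ [CB2]. So $A$ is not wild in our sense, by the last part of the proof of Theorem 1. If $A$ is wild in Drozd's sense, it has a two-parameter family of pairwise non-isomorphic indecomposable modules of one dimension, and this is incompatible with Theorem 2. So our terminology extends the usual one.

## 6. Pure resolutions over tame algebras.

The link between tameness and pure resolutions is that almost all homomorphisms factor through modules defined over a countable field.

**Lemma 6.** *Let $A$ be tame, let $K/k$ be separable, and let $X,Y$ be finite dimensional $A_K$-modules. Assume that $\operatorname{Ext}^1_{D_S\otimes K}(V_S(X),V_S(Y))=0$ for all $S$. Then every $A_K$-homomorphism $f:X\to Y$ factors through $N\otimes K$ for some finite dimensional $A$-module $N$.*

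Proof: The modules and the map are defined over a finitely generated subfield of $K$, and the hypothesis descends to it. So we may assume that $K\otimes K$ is noetherian. By Lemmas 2 and 5 we have $H^1(X,Y)=0$.

Let $\mathcal E=\operatorname{Hom}_K(Y,K)\otimes_AX$. This is a finitely generated $K\otimes K$-module, and $\operatorname{Hom}_A(X,Y)=\operatorname{Hom}_K(\mathcal E,K)$. Hence $H^1(X,Y)$ is the dual of $\operatorname{Tor}_1^{K\otimes K}(K,\mathcal E)$. It follows that $\mathcal E$ is free at the kernel of the multiplication map $K\otimes K\to K$.

The map $f$ corresponds to a $K\otimes K$-linear map $\mathcal E\to K$. By local freeness, and after clearing a denominator congruent to $1$, this map lifts to $\mathcal E\to K\otimes K$. By adjunction, $f$ lifts to an $A_K$-homomorphism $X\to Y\otimes K$, where $K$ acts on the second factor. Its image lies in $N\otimes K$ for some finite dimensional $A$-submodule $N$ of $Y$. $\square$

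**Proposition 3.** *Let $A$ be tame. There is a countable set $\mathbf s$ of finite dimensional indecomposable modules with the following property. For every finite dimensional module $Y$, only countably many finite dimensional indecomposable modules $X$ admit a map $X\to Y$ which does not factor through $\operatorname{add}\mathbf s$.*

Proof: Choose a countable elementary subfield $k_0$ of $k$ containing the structure constants of $A$. Then $A=A_0\otimes_{k_0}k$, and $k/k_0$ is separable. By Lemma 4, $A_0$ is tame. Let $\mathbf s$ consist of the indecomposable summands of the modules $N\otimes_{k_0}k$, where $N$ is a finite dimensional $A_0$-module.

We apply Lemma 6 to $A_0$ and the extension $k/k_0$. Let $X$ be indecomposable of type $G$, and suppose that some map $X\to Y$ does not factor through $\operatorname{add}\mathbf s$. Then $\operatorname{Ext}^1(V_G(X),V_G(Y))\ne0$. So $\operatorname{trdeg}Z_G=1$, the module $G$ is one of the finitely many types occurring in $Y$, and the uniserial module $V_G(X)$ is supported at one of the finitely many points in the support of $V_G(Y)$. By (T2), this leaves countably many possibilities for $X$. $\square$

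**Proposition 4.** *If $A$ is tame, then $\operatorname{ppd}N\le2$ for every module $N$. If an arbitrary algebra $A$ has only countably many finite dimensional indecomposable modules, then $\operatorname{ppd}N\le1$ for every module $N$.*

Proof: Write $h_N$ for the restriction of $\operatorname{Hom}(-,N)$ to the finite dimensional modules. Then $\operatorname{ppd}N$ is the projective dimension of $h_N$ in the category of contravariant additive functors [JL]. A module of countable dimension is the union of a sequence of finite dimensional submodules, so it has pure projective dimension at most one.

Let $\mathbf s$ be as in Proposition 3. Call a submodule $N'\subseteq N$ *$\mathbf s$-pure* if $\operatorname{Ext}^1(M,N')\to\operatorname{Ext}^1(M,N)$ is injective for all $M\in\mathbf s$. Equivalently, all maps $M\to N/N'$ with $M\in\mathbf s$ lift to $N$.

The functors $\operatorname{Ext}^1(M,-)$ commute with direct limits, and they take modules of countable dimension to spaces of countable dimension. So, by killing the kernels in countably many steps, we see that every element of a module lies in an $\mathbf s$-pure submodule of countable dimension. Unions of chains of $\mathbf s$-pure submodules are $\mathbf s$-pure. The preimage in $N$ of an $\mathbf s$-pure submodule of $N/N'$ is $\mathbf s$-pure, provided $N'$ is. Hence $N$ is the union of a continuous chain of $\mathbf s$-pure submodules $N_\alpha$, with $N_0=0$, whose factors have countable dimension.

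Fix $\alpha$, and put $Q=N_{\alpha+1}/N_\alpha$ and $F=h_{N_{\alpha+1}}/h_{N_\alpha}$. Then $F$ is a subfunctor of $h_Q$, and it contains all maps which factor through $\operatorname{add}\mathbf s$. Write $Q$ as a countable union of finite dimensional modules $Y$, and apply Proposition 3 to each of them. We find that $F$ is generated by its values on countably many indecomposable modules. These values have countable dimension.

So there is a countable direct sum $M$ of finite dimensional modules and a map $g:M\to Q$ such that $F$ is the image of $h_M\to h_Q$. We obtain an exact sequence
$$0\to h_{\operatorname{Ker}g}\to h_M\to F\to0 .$$
The module $\operatorname{Ker}g$ has countable dimension. Hence $F$ has projective dimension at most $2$. By Auslander's lemma [A1], a continuous extension of such functors has projective dimension at most $2$. This applies to $h_N$.

For the second assertion, let $\mathbf s$ be the set of all finite dimensional indecomposable modules. Then $F=h_Q$ has projective dimension at most one. $\square$

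## 7. Lower bounds and consequences.

We will use the following principle. Suppose that an additive functor commutes with direct limits and sends finitely presented modules to finitely presented modules. Then it preserves pure exact sequences and pure projective modules, so it does not increase the pure projective dimension. This applies in particular to coherent functors between module categories of finite dimensional algebras.

The next lemma is known [Ok, BBL]. We include a proof, which follows a classical argument of Kaplansky.

**Lemma 7.** *If $k$ is uncountable, the generic Kronecker module $Q=(k(x),k(x);1,x)$ has pure projective dimension at least $2$.*

Proof: Let $R=k[y,z]$, with homogeneous components $R_d$. The indecomposable preprojective modules are $P_d=(R_{d-1},R_d;y,z)$, and $\operatorname{Hom}(P_d,P_e)=R_{e-d}$. There are no non-zero maps from the other finite dimensional indecomposables to these modules. So we can define an additive functor on finite dimensional modules by sending each $P_d$ to $R$, a form to the multiplication by that form, and all other indecomposables to zero. We extend this functor by direct limits.

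The module $Q$ is the direct limit of the modules $g^{-1}P_{\deg g}$, where $g$ runs through the non-zero forms. So $Q$ is sent to the localization $L$ of $R$ at all non-zero forms. If $\operatorname{ppd}Q\le1$, we obtain a free resolution $0\to F_1\to F_0\to L\to0$.

By closing off in countably many steps, we find countable parts of bases of $F_0$ and $F_1$, spanning $F_0'$ and $F_1'$, with two properties. First, $F_1'=F_1\cap F_0'$. Second, the image of $F_0'$ in $L$ is the localization $L'$ of $R$ at a countable set of forms containing $y$. Then
$$0\to F_1/F_1'\to F_0/F_0'\to L/L'\to0$$
is a free resolution.

Since $k$ is uncountable, some form $\ell=z-cy$ divides none of the forms inverted in $L'$. The kernel of $\ell$ on $L/L'$ is isomorphic to $L'/\ell L'$. This module is non-zero, and $y$ acts bijectively on it. By the snake lemma it embeds into $(F_1/F_1')/\ell(F_1/F_1')$, which is a free $k[y]$-module. This is impossible. $\square$

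Proof of Theorem 3: The pure global dimension is zero if and only if $A$ is of finite type [A2, RT]. The upper bounds in the other cases are given by Proposition 4 and by [GJ]. Two lower bounds remain.

Let $A$ be tame with uncountably many indecomposable modules. Then $k$ is uncountable. Choose $k_0$, $A_0$ and $\mathbf s$ as in the proof of Proposition 3, and take an indecomposable module which is not in $\mathbf s$. Its identity map does not factor through $\operatorname{add}\mathbf s$. So, by Lemma 6, its type $G$ has $\operatorname{trdeg}_{k_0}Z_G=1$.

Let $x\in Z_G$ be transcendental, and let $K=k(x)$ be the rational function field. Lemma 3, applied to $A_0$, gives an $A_K$-module $X$ with $V_G(X)=D_G\otimes_{k_0(x)}K$. By $(*)$, some coherent functor on $\operatorname{Mod}A$ sends $X$ to the Kronecker module $(V_G(X),V_G(X);1,x)$. This is a direct sum of copies of the module of Lemma 7. Thus $\operatorname{ppd}X\ge2$.

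Let $A$ be wild, and take $k',T,\Phi$ for $n+1$ arrows. Let $R=k'[z_1,\dots,z_n]$, let $K$ be its quotient field, and let $Q=(K,K;1,z_1,\dots,z_n)$. Consider the functor which sends a Kronecker module $(Q_1,Q_0;q_0,\dots,q_n)$ to the quotient of $Q_0\otimes_{k'}R$ by the relations
$$q_i(w)\otimes1=q_0(w)\otimes z_i\qquad(w\in Q_1,\ 1\le i\le n).$$
It sends $Q$ to the flat $R$-module $K$. For a flat module, the pure projective dimension equals the projective dimension. By Osofsky's theorem [Os], $\operatorname{pd}_RK=\min(n,t+1)$. Hence
$$\min(n,t+1)\le\operatorname{ppd}Q\le\operatorname{ppd}\Phi T(Q)\le\operatorname{ppd}_{A_{k'}}T(Q)\le\operatorname{ppd}_AT(Q).$$
The last inequality holds because $T(Q)$ is a direct summand of $T(Q)\otimes k'$. Since $n$ is arbitrary, the proof is complete. $\square$

**Corollary 1.** *The left and the right pure global dimension of a finite dimensional algebra coincide.*

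Proof: The number of finite dimensional indecomposable modules is the same on both sides. By the duality for coherent functors [P], $A$ is wild if and only if $A^{\rm op}$ is wild. Now apply Theorem 3. $\square$

**Corollary 2.** *Let $k$ be a field of characteristic $p$ and of cardinality $\aleph_t$, with $t\ge1$. The group algebra of a finite group over $k$ has pure global dimension*

- *$0$, if the Sylow $p$-subgroups are cyclic;*
- *$2$, if $p=2$ and they are dihedral (including the Klein four group), semidihedral or generalized quaternion;*
- *$t+1$, otherwise.*

Proof: Every field of characteristic $p$ is separable over $\mathbb F_p$. By Lemma 4, the question whether the group algebra is wild can therefore be decided over $\bar{\mathbb F}_p$, where the answer is given in [BD]. If the Sylow subgroups are cyclic, the algebra is of finite type. Otherwise they have a quotient which is elementary abelian of rank two. Inflation and induction then yield uncountably many indecomposable modules. Now apply Theorem 3. $\square$

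Let us return to the canonical algebras of [RR], say over an algebraically closed field of cardinality $\aleph_t$ with $t\ge2$. Their splitting theory does not distinguish the three representation types, but Theorem 3 separates the tame algebras from the wild ones. For domestic and tubular algebras, every module has a pure resolution of length two by direct sums of finite dimensional modules. This includes all modules of irrational slope. For wild canonical algebras the pure global dimension is $t+1$, the largest value which the size of the field allows.
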